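\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\SL}{SL}
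\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}

\title{On algebraic vector bundles over quotients of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Serre's problem for rings of invariants asks whether every algebraic vector bundle over the quotient $V\git G$ of a representation of a complex reductive group is trivial. We prove that the answer is positive for all representations of $G$ if and only if the identity component of $G$ is a torus. In particular, projective modules over the ring of polynomial invariants of any finite linear group are free. In the other direction, the algebra of covariants of the binary cubic carries a one-parameter family of projective modules of rank $2$, no two of which are stably isomorphic.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

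Let $G$ be a complex reductive group, possibly disconnected, and let $V$ be a representation of $G$. This paper concerns finitely generated projective modules over the ring of invariants $\C[V]^G$, that is, algebraic vector bundles over $V\git G=\Spec\C[V]^G$. We determine the groups $G$ for which all such modules are free.

When $G$ is trivial, this is Serre's problem, solved by D.~Quillen and A.~Suslin \cite{Qu,Su1}. The study of the same problem for rings of invariants goes back to D.~F.~Anderson \cite{An}. If $G$ is abelian, then $\C[V]^G$ is a normal monoid algebra, and its projective modules are free by J.~Gubeladze's solution of Anderson's conjecture \cite{Gu}. Much less is known for non-abelian groups. If $G$ is finite and $V/G$ has an isolated singularity, then vector bundles over $V/G$ are \emph{stably} trivial \cite{PS}.

The question also belongs to the equivariant Serre problem, which asks whether every $G$-vector bundle over $V$ is the product of $V$ with a representation \cite{BH,Kr}. That problem has a positive answer for abelian groups \cite{MMP}, and a negative answer for all connected non-abelian groups by work of G.~Schwarz and F.~Knop \cite{Sc,Kn}. Vector bundles over $V\git G$ correspond to those $G$-vector bundles whose fiber at the origin is a trivial representation, and the known counterexamples are not of this kind. To our knowledge, no non-trivial vector bundle over a variety $V\git G$ was known, while triviality was open even for finite groups. We prove:

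\begin{theorem}\label{thm:main}
Let $G$ be a complex reductive group with identity component $G^0$.
\begin{enumerate}
\item If $G^0$ is a torus, for instance if $G$ is finite, then for every representation $V$ of $G$, every algebraic vector bundle over $V\git G$ is trivial.
\item If $G^0$ is not a torus, then there is a representation $V$ of $G$ such that $V\git G$ carries uncountably many stable isomorphism classes of algebraic vector bundles.
\end{enumerate}
\end{theorem}

The smallest counterexample is a classical ring. Write $V_d$ for the space of binary forms of degree $d$.

\begin{example}[see Theorem \ref{thm:cubic}]
The quotient $(V_1\oplus V_3)\git\SL_2$ is the threefold $u^2v=y^2-x^3$. It carries explicit vector bundles $P_\lambda$ of rank $2$, for $\lambda\in\C$, no two of which are stably isomorphic. There is no counterexample of smaller dimension.
\end{example}

The proof of Theorem \ref{thm:main} has a stable part and an unstable part. The stable part starts from a formula of G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel for $K_0$ of a graded ring in terms of differential forms \cite{CHWW2}. This formula readily gives $K_0(V\git G)=\Z$ when $G^0$ is a torus. For the other groups, we construct non-zero classes from covariants with values in the coadjoint representation that do not come from invariant $1$-forms.

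The unstable part is the following statement. It belongs to the circle of Suslin's question on completing unimodular rows over polynomial rings, for which positive results were obtained under restrictions on the dimension (see \cite{Ra} and \cite[Chapter VIII]{La}).

\begin{theorem}\label{thm:cones}
Let $R=\bigoplus_{i\geq0}R_i$ be a finitely generated graded $\C$-algebra with $R_0=\C$. Then every finitely generated stably free $R$-module is free.
\end{theorem}

Since $\Spec R$ is singular, we apply $\A^1$-homotopy theory on its \'etale neighborhoods in an affine space. The obstructions that arise have coefficients in sheaves built from the homotopy sheaves of $\A^n\setminus0$, almost none of which have been computed. However, the rational calculations of A.~Asok, J.~Fasel and M.~Hopkins \cite{AFH} show that the obstructions are torsion, and we remove them by a divisibility argument. T.~Brazelton, M.~Opie and T.~Syed \cite{BOS} combine torsion and divisibility in this way to treat an uncomputed homotopy sheaf on smooth affine fourfolds. The divisibility we need holds in all cohomological degrees. It comes from a version of the rigidity argument of Suslin \cite{Su3,SV}, with O.~Gabber's affine base change theorem \cite{Ga} as the input.

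\subsection{Conventions}
\begin{itemize}
\item All schemes are separated and of finite type over $\C$, apart from henselizations. Representations are algebraic and finite-dimensional.
\item A \emph{cone} is a scheme $Y=\Spec R$ with $R$ as in Theorem \ref{thm:cones}. Its vertex is denoted by $o$. We put $\widetilde K_0(Y)=K_0(Y)/\Z$.
\item Every quotient $V\git G$ is a normal cone. Quotients of smooth affine varieties by reductive groups have rational singularities \cite{Bo}.
\item We write $\pi_i$ for $\A^1$-homotopy sheaves. Cohomology with coefficients in a strictly $\A^1$-invariant sheaf is Nisnevich cohomology. Such a sheaf $\mathbf A$ is \emph{torsion} if $\mathbf A\otimes\Q=0$.
\item $\SH$ is the stable motivic homotopy category of $\C$, and $H\Z$ is the motivic cohomology spectrum.
\end{itemize}

\section{Background and tools}

This section records the results from the literature on which the proofs depend. Sections \ref{ss:spheres}--\ref{ss:motives} are used only for Theorem \ref{thm:cones}. Section \ref{ss:forms} is used only in Section \ref{sec:K0}.

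\subsection{Motivic spheres and unimodular rows}\label{ss:spheres}

Let $\Um_n(A)$ be the set of unimodular rows of length $n$ over a ring $A$, and let $E_n(A)$ be the elementary group.

\begin{theorem}\label{thm:spheres}
Let $n\geq3$ and $Q=\A^n\setminus0$.
\begin{enumerate}
\item The space $Q$ is $\A^1$-$(n-2)$-connected, and $\pi_{n-1}Q=\KMW_n$ \cite[Theorem 6.40]{Mo}.
\item For $U=\Spec A$ smooth, the natural map $\Um_n(A)/E_n(A)\to[U,Q]_{\A^1}$ is bijective \cite{Mo,Fa,AHW}.
\item The fundamental class $Q\to K(\Z(n),2n-1)$ induces isomorphisms on the sheaves $\pi_i(-)\otimes\Q$ for all $i$ \cite[\S4.3 and \S5]{AFH}.
\item If $(a_1,\dots,a_n)$ is unimodular over a commutative ring, then the row $(a_1^{(n-1)!},a_2,\dots,a_n)$ can be completed to an invertible matrix \cite{Su2}.
\end{enumerate}
\end{theorem}

We use Moore--Postnikov towers in the following form \cite[Theorem 6.1.1]{AF}. Let $\mathcal E\to\mathcal B$ be a map of pointed $\A^1$-simply connected motivic spaces whose fiber $\mathcal F$ is also $\A^1$-simply connected. The successive obstructions to lifting a map $U\to\mathcal B$ to $\mathcal E$ lie in the groups $H^{i+1}(U,\pi_i\mathcal F)$ with $i\geq2$, and they are compatible with pullback in the smooth scheme $U$. These groups vanish for $i\geq\dim U$.

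\subsection{Homotopy modules and slices}

If $\mathbf A$ is a term of a homotopy module, then each functor $H^i(-,\mathbf A)$ on smooth schemes is represented by an object of $\SH$. This applies, for example, to $\KMW_n/m$. The next theorem, conjectured by T.~Bachmann and M.~Yakerson \cite{BY}, extends this to arbitrary coefficients in high degrees.

\begin{theorem}[{Bachmann \cite{Ba}; see also \cite[\S2.2]{ABH}}]\label{thm:bachmann}
For every strictly $\A^1$-invariant sheaf $\mathbf A$, there are a term $\mathbf A'$ of a homotopy module and a morphism $\mathbf A'\to\mathbf A$ which induces an isomorphism $\mathbf A'_{-2}\to\mathbf A_{-2}$ on double contractions.
\end{theorem}

Here $\mathbf A'$ is the zeroth homotopy sheaf of the $2$-effective cover of $\mathbf A$. That two contractions suffice uses that the characteristic is zero.

\begin{corollary}\label{cor:rep}
For $\mathbf A$ strictly $\A^1$-invariant and $i\geq3$, the functor $H^i(-,\mathbf A)$ on smooth schemes is represented by an object of $\SH$.
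\end{corollary}
\begin{proof}
The map $\mathbf A'\to\mathbf A$ induces an isomorphism on Rost--Schmid complexes \cite[Chapter 5]{Mo} in degrees at least $2$. It therefore induces an isomorphism on cohomology in degrees at least $3$.
\end{proof}

For $E\in\SH$, let $f_{j+1}E\to f_jE\to s_jE$ be the cofiber sequences of the slice tower. Each slice $s_jE$ is an $H\Z$-module \cite{Pe}.

\begin{theorem}[{Levine \cite[Theorem 4]{Le}}]\label{thm:levine}
Let $E\in\SH$ be compact, and let $i,j,d$ be integers. There is $j'\geq j$ such that $\pi_{i,0}(f_{j'}E)(L)\to\pi_{i,0}(f_jE)(L)$ is zero for every finitely generated field $L/\C$ of transcendence degree at most $d$.
\end{theorem}

\begin{corollary}\label{cor:levine}
Let $E\in\SH$ be compact and $d\geq0$. There is $j\geq0$ such that
\[
[\Sigma^\infty X_+,f_jE]\longrightarrow[\Sigma^\infty X_+,f_0E]
\]
is zero for every smooth scheme $X$ of dimension at most $d$.
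\end{corollary}
\begin{proof}
Choose $0=j_0\leq j_1\leq\dots\leq j_{d+1}$ such that each map $f_{j_{a+1}}E\to f_{j_a}E$ satisfies the conclusion of Theorem \ref{thm:levine} for $0\leq i\leq d$. A section of a strictly $\A^1$-invariant sheaf is determined by its values at generic points. Hence these maps are zero on the restrictions of the sheaves $\pi_{i,0}$ to the small Nisnevich site of $X$.

For any $E'\in\SH$, the descent spectral sequence gives a natural filtration of $[\Sigma^\infty X_+,E']$ whose graded pieces are subquotients of $H^i(X,\pi_{i,0}E')$ for $0\leq i\leq d$. Each of our $d+1$ maps raises this filtration, so their composite is zero.
\end{proof}

\subsection{Motives over a base}\label{ss:motives}

Let $\DM(S)$ be the category of integral cdh-motives over $S$, with unit $\one$. These categories have the six operations and agree with the categories of $H\Z$-modules. Over a smooth base they compute the usual motivic cohomology \cite{CD1}. For each integer $l\geq1$ there is an \'etale realization
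\[
\DM(S)\longrightarrow D(S_{\text{\'et}},\Z/l),
\]
which commutes with Tate twists, with $f^*$ and $f_!$, and with $p_\sharp$ for $p$ smooth \cite{CD1,CD2}. If $p$ is smooth of relative dimension $1$, then $p_\sharp\simeq p_!(1)[2]$ on both sides. We also need:

\begin{theorem}[Gabber \cite{Ga}]\label{thm:gabber}
Let $(A,I)$ be a henselian pair and $K$ a bounded complex of torsion \'etale sheaves on $\Spec A$. Then restriction $H^*_{\text{\rm\'et}}(\Spec A,K)\to H^*_{\text{\rm\'et}}(\Spec A/I,K)$ is an isomorphism.
\end{theorem}

\subsection{Differential forms and $K_0$ of cones}\label{ss:forms}

Let $\Omega^p_h$ be the $h$-sheafification of the presheaf of $p$-forms over $\C$, and put
\[
\D^{p,q}(Y)=H^q_h(Y,\Omega^p_h).
\]
This complex vector space is contravariant in $Y$.

\begin{proposition}\label{prop:forms}
The groups $\D^{p,q}$ have the following properties.
\begin{enumerate}
\item For $Y$ smooth, $\D^{p,q}(Y)=H^q(Y,\Omega^p_Y)$. In general it is the $q$-th hypercohomology of the Du Bois complex $\underline\Omega^p_Y$. In particular, for $Y$ affine it is a finitely generated $\cO(Y)$-module, compatible with \'etale base change \cite{HJ}.
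\item The groups $\D^{p,*}$ have long exact sequences for abstract blow-up squares, and they agree with the corresponding cdh-cohomology groups \cite{HJ}.
\item If $Y$ has rational singularities, then $\D^{0,q}(Y)=H^q(Y,\cO_Y)$ \cite{Ko} and $\D^{p,0}(Y)=H^0(Y_{\mathrm{reg}},\Omega^p)$ \cite[Corollary 1.12]{KS}.
\item If $Y$ is a normal affine toric variety, then $\D^{p,q}(Y)=0$ for $q>0$ \cite[Theorem 4.1]{CHWW1}.
\end{enumerate}
\end{proposition}

\begin{theorem}[{\cite[Theorem 1.2]{CHWW2}}]\label{thm:CHWW}
For a normal cone $Y$, there is an isomorphism
\[
\widetilde K_0(Y)\cong\bigoplus_{i=1}^{\dim Y-1}H^i_{\mathrm{cdh}}(Y,\Omega^i_{/\Q})\big/\,d\,H^i_{\mathrm{cdh}}(Y,\Omega^{i-1}_{/\Q}).
\]
\end{theorem}

\begin{corollary}\label{cor:K0}
Let $Y$ be a normal cone.
\begin{enumerate}
\item If $\D^{p,q}(Y)=0$ for all $p$ and all $q>0$, then $\widetilde K_0(Y)=0$.
\item If $Y$ has rational singularities and $\dim Y\geq2$, then $\D^{1,1}(Y)$ is a direct summand of $\widetilde K_0(Y)$.
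\end{enumerate}
\end{corollary}
\begin{proof}
On smooth schemes, $\Omega^i_{/\Q}$ has a natural finite filtration with quotients $\Omega^{i-p}_{\C/\Q}\otimes_\C\Omega^p$. The same is then true after cdh-sheafification. This proves (1).

In case (2), we have $\D^{0,1}(Y)=\D^{0,2}(Y)=0$ by Proposition \ref{prop:forms}(3). Thus the summand with $i=1$ is $H^1_{\mathrm{cdh}}(Y,\Omega^1_{/\Q})$, and the filtration identifies it with $\D^{1,1}(Y)$.
\end{proof}

\section{Stably free modules over cones}\label{sec:cones}

Let $Y=\Spec R$ be a cone. Homogeneous generators of positive degrees $w_1,\dots,w_N$ give a closed embedding $Y\subset\A^N$. The morphism
\[
\mu\colon\A^N\times\A^1\to\A^N,\qquad\mu(x,t)=(t^{w_1}x_1,\dots,t^{w_N}x_N)
\]
restricts to a morphism $Y\times\A^1\to Y$.

By a \emph{neighborhood} we mean an affine scheme $U$ with an \'etale map $\epsilon\colon U\to\A^N$ that is an isomorphism over $Y$. Every neighborhood is smooth of dimension $N$, contains $Y$ as a closed subscheme, and is pointed by $o$. The neighborhoods form a cofiltered system whose limit is the henselization of $\A^N$ along $Y$. To \emph{shrink} $U$ is to replace it by a neighborhood mapping to it.

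The argument has three steps.
\begin{enumerate}
\item[(Step 1)] After shrinking $U$, the map to $U$ on motives agrees with the constant map modulo any given integer (Section \ref{ss:step1}).
\item[(Step 2)] Reduced torsion classes in any theory represented in $\SH$ vanish after shrinking (Section \ref{ss:step2}).
\item[(Step 3)] For $n\geq3$ and $m\geq1$, every unimodular row of length $n$ over $R$ is elementarily equivalent to one of the form $(a_1^m,a_2,\dots,a_n)$ (Section \ref{ss:step3}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Unimodular rows of length at most $2$ are always completable. For $n\geq3$, Step 3 with $m=(n-1)!$ and Theorem \ref{thm:spheres}(4) show that every unimodular row of length $n$ over $R$ is completable. Hence $P$ is free whenever $P\oplus R$ is free. The theorem follows by induction on the number of free summands added.
\end{proof}

\subsection{Rigidity for motives}\label{ss:step1}

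\begin{proposition}\label{prop:step1}
Let $U$ be a neighborhood and $l\geq1$. There is a map of neighborhoods $\rho\colon U'\to U$ such that $M(\rho)-M(c)$ is divisible by $l$ in $\Hom_{\DM(\C)}(M(U'),M(U))$, where $c\colon U'\to U$ is the constant map with value $o$.
\end{proposition}

For a smooth scheme $S$ and a smooth morphism $p\colon C\to S$ of relative dimension $1$, put
\[
h(C/S)=\Hom_{\DM(S)}(\one,p_\sharp\one).
\]
A section $s$ of $p$ defines an element $[s]\in h(C/S)$. Applying $a_\sharp$, where $a\colon S\to\Spec\C$ is the structure map, gives a homomorphism
\begin{equation}\label{eq:forget}
h(C/S)\to\Hom_{\DM(\C)}(M(S),M(C)),\qquad[s]\mapsto M(s).
\end{equation}

\begin{lemma}\label{lem:inj}
\'Etale realization induces an injection $h(C/S)/l\to H^0_{\text{\rm\'et}}(S,p_\sharp\Z/l)$.
\end{lemma}
\begin{proof}
By compactification and resolution of singularities, we may factor $p$ as an open immersion $j\colon C\to\overline C$ followed by a proper morphism, where $\overline C$ is smooth over $\C$ and $\overline C\setminus C=Z_1\cup\dots\cup Z_r$ is a simple normal crossings divisor. We do not require $\overline C$ to be flat over $S$. Since $p_\sharp\simeq p_!(1)[2]$, we have
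\[
h(C/S)=\Hom_{\DM(\overline C)}(\one,j_!\one(1)[2]).
\]
Thus $h(C/S)/l$ injects into $H^2(\overline C,j_!\Z/l(1))$. It remains to show that this group injects into $H^2_{\text{\'et}}(\overline C,j_!\mu_l)=H^0_{\text{\'et}}(S,p_\sharp\Z/l)$.

For $I\subset\{1,\dots,r\}$, put $Z_I=\bigcap_{a\in I}Z_a$, with $Z_\emptyset=\overline C$. By localization, the complexes computing our two groups are the total fibers of the cubes
\[
I\mapsto R\Gamma(Z_I,\Z/l(1))\qquad\text{and}\qquad I\mapsto R\Gamma_{\text{\'et}}(Z_I,\mu_l).
\]
Each $Z_I$ is smooth. By the Kummer sequence, the comparison map for $Z_I$ is bijective in degrees at most $1$ and injective in degree $2$. Its cone is therefore concentrated in cohomological degrees at least $2$. This property passes to total fibers, and it gives the required injectivity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step1}]
Consider
\[
C=\{(u,t,u')\in U\times\A^1\times U\;:\;\mu(\epsilon(u),t)=\epsilon(u')\}.
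\]
Let $p$ and $g$ be the projections to the first and the last factor. The scheme $C$ is \'etale over $U\times\A^1$, so $p$ is smooth of relative dimension $1$. It has the sections
\[
s_1(u)=(u,1,u),\qquad s_0(u)=(u,0,o).
\]
The composite $gs_1$ is the identity, and $gs_0$ is constant.

Over $Y\subset U$, the two sections factor through the $Y$-morphism
\[
\A^1_Y\to C_Y,\qquad(y,t)\mapsto(y,t,\mu(y,t)).
\]
By homotopy invariance, the sections $0$ and $1$ of $\A^1_Y$ have the same \'etale class. Since $p_\sharp$ commutes with base change, the \'etale class of $[s_1]-[s_0]$ restricts to zero on $Y$.

The complex $p_\sharp\Z/l=Rp_!\mu_l[2]$ is bounded and torsion. By Theorem \ref{thm:gabber}, our class vanishes on the henselization. By continuity, it vanishes on some neighborhood $U'\to U$. Lemma \ref{lem:inj} now shows that $[s_1]-[s_0]$ is divisible by $l$ in $h(C_{U'}/U')$. To conclude, apply \eqref{eq:forget} and compose with the map $M(C_{U'})\to M(U)$ induced by $g$.
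\end{proof}

\subsection{Rigidity for torsion classes}\label{ss:step2}

\begin{proposition}\label{prop:step2}
Let $U$ be a neighborhood and $F\in\SH$. Every torsion element of $[\Sigma^\infty(U,o),F]$ vanishes after shrinking $U$.
\end{proposition}
\begin{proof}
Let $\alpha$ be such an element, with $l\alpha=0$. If $F$ is an $H\Z$-module, then $\alpha$ corresponds to a map $M(U)\to F$ which is killed by $l$ and vanishes on $M(o)$. The assertion then follows from Proposition \ref{prop:step1}.

In general, $\alpha$ factors through the canonical map $\beta$ from $\Sigma^\infty(U,o)$ to $E=\Sigma^\infty(U,o)/l$. It suffices to show that $\beta$ vanishes after shrinking its source, with $E$ held fixed. The spectrum $E$ is compact, it satisfies $E=f_0E$, and its identity map is killed by $l^2$. Hence each slice $s_jE$ is an $H\Z$-module whose identity map is killed by $l^2$.

Suppose that $\beta$ lifts to $f_jE$ over some neighborhood. By the first paragraph, the image of this lift in $s_jE$ vanishes after shrinking, and $\beta$ then lifts to $f_{j+1}E$. So for every $j$ there is a neighborhood over which $\beta$ lifts to $f_jE$. All neighborhoods have dimension $N$, and Corollary \ref{cor:levine} finishes the proof.
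\end{proof}

\begin{corollary}\label{cor:step2}
Let $\mathbf A$ be a torsion strictly $\A^1$-invariant sheaf. Assume either that $i\geq3$, or that $i\geq1$ and $\mathbf A$ is a term of a homotopy module. Then every class in $H^i(U,\mathbf A)$ vanishes after shrinking $U$.
\end{corollary}
\begin{proof}
The functor $H^i(-,\mathbf A)$ is represented in $\SH$; in the first case this is Corollary \ref{cor:rep}. It vanishes on the point $o$. It takes values in torsion groups, since cohomology commutes with filtered colimits of sheaves. Now apply Proposition \ref{prop:step2}.
\end{proof}

\subsection{Roots of unimodular rows}\label{ss:step3}

\begin{proposition}\label{prop:step3}
Let $n\geq3$ and $m\geq1$. Every $E_n(R)$-orbit in $\Um_n(R)$ contains a row of the form $(a_1^m,a_2,\dots,a_n)$.
\end{proposition}
\begin{proof}
Let $Q=\A^n\setminus0$, pointed by $(1,0,\dots,0)$. Define $\psi\colon Q\to Q$ by
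\[
\psi(x_1,\dots,x_n)=(x_1^m,x_2,\dots,x_n).
\]
This map has degree $m$ in $GW(\C)=\Z$. It therefore acts as multiplication by $m$ both on $\pi_{n-1}Q=\KMW_n$ and on the fundamental class. By Theorem \ref{thm:spheres}(3), it acts invertibly on $\pi_iQ\otimes\Q$ for every $i$.

Let $\kappa\colon Q\to K(\KMW_n/m,n-1)$ be the map inducing the projection on $\pi_{n-1}$, and let $Q'$ be its fiber. Then $Q'$ is $\A^1$-$(n-2)$-connected, $\pi_{n-1}Q'=m\KMW_n$, and $\pi_iQ'=\pi_iQ$ for $i\geq n$. The composite $\kappa\psi$ is zero on $\pi_{n-1}$, hence null. So $\psi$ lifts to a map $\psi'\colon Q\to Q'$, which is surjective on $\pi_{n-1}$ and bijective on all rationalized homotopy sheaves. Its fiber $\mathcal F$ is thus $\A^1$-$(n-2)$-connected, and in particular $\A^1$-simply connected. All the sheaves $\pi_i\mathcal F$ are torsion.

Now let $v\in\Um_n(R)$, and choose $w$ with $v\cdot w=1$. Lift $v$ and $w$ to rows of polynomials on $\A^N$, and invert their scalar product. This extends $v$ to a morphism $\tilde v\colon U\to Q$ on a neighborhood $U$.

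The composite $\kappa\tilde v$ is a class in $H^{n-1}(U,\KMW_n/m)$. By Corollary \ref{cor:step2}, it vanishes after shrinking $U$, and $\tilde v$ then lifts to $Q'$. The obstructions to lifting further along $\psi'$ lie in $H^{i+1}(U,\pi_i\mathcal F)$ for $2\leq i<N$. By the same corollary, we can remove them one at a time by shrinking. After finitely many steps, $\tilde v$ is $\A^1$-homotopic to $\psi\circ a$ for some $a\in[U,Q]_{\A^1}$.

By Theorem \ref{thm:spheres}(2), the class $a$ is represented by a unimodular row $(a_1,\dots,a_n)$ over $\cO(U)$, and $\tilde v$ is elementarily equivalent to $(a_1^m,a_2,\dots,a_n)$. Restricting to $Y$ proves the proposition.
\end{proof}

\section{The Grothendieck group of a quotient}\label{sec:K0}

The two results of this section are the following.

\begin{proposition}\label{prop:toral}
If $G^0$ is a torus, then $\D^{p,q}(V\git G)=0$ for every representation $V$, every $p$ and every $q>0$.
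\end{proposition}

\begin{proposition}\label{prop:nontoral}
If $G^0$ is not a torus, then there is a representation $V$ with $\dim V\git G\geq3$ and $\D^{1,1}(V\git G)\neq0$.
\end{proposition}

Together with Theorem \ref{thm:cones}, they give the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $G^0$ is a torus, then $\widetilde K_0(V\git G)=0$ by Proposition \ref{prop:toral} and Corollary \ref{cor:K0}(1). So every finitely generated projective $\C[V]^G$-module is stably free, hence free by Theorem \ref{thm:cones}.

Otherwise, choose $V$ as in Proposition \ref{prop:nontoral}. By Corollary \ref{cor:K0}(2), the group $\widetilde K_0(V\git G)$ contains a non-zero complex vector space, so it is uncountable.
\end{proof}

\subsection{Finite extensions of tori}

\begin{proof}[Proof of Proposition \ref{prop:toral}]
The variety $X=V\git G^0$ is a normal affine toric variety, and $V\git G=X/\Gamma$ for the finite group $\Gamma=G/G^0$. Both $X\to X/\Gamma$ and $\Gamma\times X\to X\times_{X/\Gamma}X$ are finite and surjective, hence $h$-covers. It follows that the free $h$-sheaf of $\Q$-vector spaces on $X/\Gamma$ is the sheaf of $\Gamma$-coinvariants of the one on $X$. In particular it is a direct summand. Taking Ext groups into $\Omega^p_h$ shows that $\D^{p,q}(X/\Gamma)$ is a direct summand of $\D^{p,q}(X)$. The latter vanishes for $q>0$ by Proposition \ref{prop:forms}(4).
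\end{proof}

\subsection{Covariants and $1$-forms}

Let $H$ be a non-trivial connected semisimple group with Lie algebra $\h$, and let $W$ be a representation of $H$. Put $R=\C[W]^H$, and let $\pi\colon W\to Y=\Spec R$ be the quotient map. Contraction with the vector fields of the action is an $H$-equivariant map of graded $\C[W]$-modules
\[
\iota\colon\Omega^1(W)\longrightarrow\C[W]\otimes\h^*.
\]
Here $\h^*$ has degree $0$, and the differential of a linear form has degree $1$. Let $M$ be the cokernel of $\iota$. Since $H$ is reductive, $M^H$ is the $R$-module of covariants $W\to\h^*$ modulo contractions of invariant $1$-forms.

Let $W^\circ\subset W$ be the open set of points with closed orbit and trivial stabilizer.

\begin{lemma}\label{lem:criterion}
Assume that $W\setminus W^\circ$ has codimension at least $2$. Assume also that $M^H$ contains a non-zero homogeneous element of positive degree whose support is the vertex of $Y$. Then $\D^{1,1}(Y)\neq0$.
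\end{lemma}
\begin{proof}
The set $Y^\circ=\pi(W^\circ)$ is open and smooth, and $W^\circ=\pi^{-1}(Y^\circ)$ is a principal $H$-bundle over it \cite{Lu}. As $H$ is connected and has no non-trivial characters, $R$ is factorial, so the preimage of a divisor in $Y$ is a divisor in $W$. Hence $Y\setminus Y^\circ$ has codimension at least $2$.

Represent the given element by a covariant $\phi$ of degree $e>0$. Let $h_1,\dots,h_r$ be homogeneous generators of the ideal of the vertex. By assumption, there are invariant forms $\omega_i\in\Omega^1(W_{h_i})$ of degree $e$ with $\iota(\omega_i)=\phi$. The differences $\omega_i-\omega_j$ are invariant and horizontal. They therefore descend to forms $\omega_{ij}$ on $Y^\circ\cap Y_{h_ih_j}$, which define a \v Cech class
\[
c^\circ\in H^1(Y^\circ,\Omega^1).
\]

We claim that $c^\circ\neq0$. Otherwise $\omega_{ij}=\beta_i-\beta_j$ for forms $\beta_i$ on $Y^\circ\cap Y_{h_i}$. The forms $\omega_i-\pi^*\beta_i$ then glue to an invariant form $\omega$ on $W^\circ$ with $\iota(\omega)=\phi$. By the codimension hypothesis, $\omega$ extends to $W$. This contradicts the assumption that $\phi$ is non-zero in $M^H$.

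It remains to show that $c^\circ$ is the restriction of a class in $\D^{1,1}(Y)$. Let $\widetilde Y\to Y$ be the weighted blow-up of the vertex. It is proper and is an isomorphism over $Y\setminus o$. Its reduced fiber over $o$ is the prime divisor $X=\Proj R$, on which $\Gm$ acts trivially. It is covered by the open sets
\[
\widetilde Y_i=\Spec(R_{h_i})_{\geq0}=(W_{h_i}\times\A^1)\git(H\times\Gm),
\]
so it has rational singularities.

The generic fiber of the projection $\widetilde Y\to X$ is $\Spec\C(X)[s]$, where $s$ is homogeneous of positive degree. A rational $1$-form of degree $e>0$ can be written as
\[
s^a\Big(\beta+f\,\frac{ds}{s}\Big),\qquad a\geq1,\quad\beta\in\Omega^1_{\C(X)},\quad f\in\C(X).
\]
It is thus regular at the generic point of $X$. Consequently $\omega_{ij}$ is regular in codimension one on $\widetilde Y_i\cap\widetilde Y_j$. By Proposition \ref{prop:forms}(3), it is a section of $\Omega^1_h$ over this open set. Its restriction to $X$ is zero, because it has degree $e\neq0$ and $\Gm$ acts trivially on $X$.

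The cocycle $(\omega_{ij})$ therefore defines a class in $\D^{1,1}(\widetilde Y)$ that restricts to $c^\circ$ on $Y^\circ$ and to zero on $X$. By the exact sequence
\[
\D^{1,1}(Y)\to\D^{1,1}(\widetilde Y)\oplus\D^{1,1}(o)\to\D^{1,1}(X),
\]
this class comes from $\D^{1,1}(Y)$.
\end{proof}

\subsection{Groups of rank one}

We verify the hypotheses of Lemma \ref{lem:criterion} for one representation of each semisimple group of rank one.

\begin{lemma}\label{lem:SL2}
For $H=\SL_2$ and $W=V_1\oplus V_3$, we have $\D^{1,1}(W\git H)\neq0$.
\end{lemma}
\begin{proof}
The stabilizer of a point with closed orbit is reductive, so it is finite or contains a maximal torus. Since $0$ is not a weight of $W$, every non-zero closed orbit has finite stabilizers. It follows that every orbit outside the null cone $\pi^{-1}(o)$ is closed with finite stabilizers. Thus $\iota$ is surjective outside the null cone, and all of $M^H$ is supported at the vertex.

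The null cone is swept out by the $3$-dimensional sum of the positive weight spaces, so it has dimension at most $4$. The stabilizer of a non-zero vector in $V_1$ is unipotent. Hence $W\setminus W^\circ$ lies in the union of the null cone and $0\oplus V_3$, and it has codimension at least $2$.

Finally, there is a non-zero equivariant bilinear map $\phi\colon V_1\times V_3\to V_2\cong\h^*$. There is no non-zero invariant $1$-form of bidegree $(1,1)$, since $(V_1\otimes V_3)^H=0$. As $\iota$ preserves bidegrees, $\phi$ is non-zero in $M^H$. Now apply Lemma \ref{lem:criterion}.
\end{proof}

\begin{lemma}\label{lem:SO3}
Let $H=\SO_3$, and let $W$ be the space of triples $(A,B,C)$ of traceless symmetric $3\times3$ matrices. Then $\D^{1,1}(W\git H)\neq0$.
\end{lemma}
\begin{proof}
The weights of $W$ are $0,\pm1,\pm2$, each with multiplicity $3$. A point that is not stable is conjugate to a point in the sum of the non-negative weight spaces. A stable point with non-trivial stabilizer is conjugate to a point in the sum of the even weight spaces. Both sums have dimension $9$, so $\dim(W\setminus W^\circ)\leq12$, whereas $\dim W=15$.

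Let $\xi$ be the generic skew-symmetric matrix, whose entries span $\h^*$. The image of $\iota$ is generated by the entries of the commutators $[\xi,A]$, $[\xi,B]$ and $[\xi,C]$. We consider the covariant
\[
\phi(A,B,C)=\tr(\xi ABC).
\]

\emph{The class of $\phi$ in $M^H$ is non-zero.} By the Clebsch--Gordan formula, the only trilinear invariant is $\tr(ABC)$, up to a scalar. So the invariant $1$-forms of multidegree $(1,1,1)$ are spanned by $\tr(dA\,BC)$ and its cyclic permutations. We have
\[
\iota(\tr(dA\,BC))=\tr([\xi,A]BC)=\phi(A,B,C)-\phi(B,C,A).
\]
Hence every trilinear covariant in the image of $\iota$ has cyclic sum zero. Take $A=E_{12}+E_{21}$, $B=E_{23}+E_{32}$ and $C=\diag(-1,1,0)$, where the $E_{ij}$ are matrix units. Then
\[
ABC+BCA+CAB=E_{31}-E_{13}.
\]
This matrix is skew-symmetric and non-zero, so the cyclic sum of $\phi$ does not vanish.

\emph{The class of $\phi$ is supported at the vertex.} Let $y\neq o$ be a closed point of $Y$, and let $w$ lie in the closed orbit over $y$. If $w$ has finite stabilizer, then $\iota$ is surjective along this orbit. The support of $M$ is closed and $H$-stable, so its image in $Y$ is closed and misses $y$. Thus $M^H$ vanishes at $y$.

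Otherwise $w$ is fixed by a maximal torus. After conjugation, its three components are multiples of $\diag(1,1,-2)$, not all zero. Say that the first is non-zero; the other cases are identical. Over the henselization $R'$ of $R$ at $y$, the characteristic polynomial of $A$ factors as $(z-\lambda)q(z)$ with $q(\lambda)$ a unit. Then $\Pi=q(A)/q(\lambda)$ is a symmetric idempotent matrix of rank $1$ over $\C[W]\otimes_RR'$. Put $\Pi'=1-\Pi$.

We now regard $\xi$ as a matrix with entries in $M\otimes_RR'$. It commutes with $A$, $B$ and $C$, and hence with $\Pi$. An alternating form on a module of rank $1$ is zero, so $\Pi\xi\Pi=0$. Therefore
\[
\xi\Pi=\Pi\xi=0,\qquad\xi=\Pi'\xi\Pi'.
\]
Let $T$ be one of $A$, $B$, $C$, and put $T'=\Pi'T\Pi'$. Since $\xi T\Pi=T\xi\Pi=0$, we have $\xi T=\xi T'$, and likewise $T\xi=T'\xi$. On the image of $\Pi'$, which has rank $2$, the operator $T'$ is symmetric and $\xi$ is skew-symmetric. This gives $\xi T'+T'\xi=\tr(T')\xi$. It follows that
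\[
\xi T=\tfrac12\tr(T')\,\xi.
\]
Applying this three times shows that $\phi$ is a multiple of $\tr(\xi)=0$ in $M\otimes_RR'$. As $M^H$ is a direct summand of $M$ and $R'$ is faithfully flat over the local ring at $y$, the class of $\phi$ vanishes at $y$. Lemma \ref{lem:criterion} applies.
\end{proof}

\subsection{Passing to larger groups}

\begin{proof}[Proof of Proposition \ref{prop:nontoral}]
Since $G^0$ is not a torus, $G$ has a closed subgroup $H$ isomorphic to $\SL_2$ or $\SO_3$. Let $W$ be the representation of $H$ given by Lemma \ref{lem:SL2} or Lemma \ref{lem:SO3}.

The homogeneous space $G/H$ is affine, so there are a representation $V'$ of $G$ and a point $v\in V'$ with closed orbit and stabilizer $H$. Choose a representation $V''$ of $G$ whose restriction to $H$ contains $W$, and put $V=V'\oplus V''$. The slice representation $N$ of $H$ at $(v,0)$ contains $W$ as a direct summand. Hence $W\git H$ is a retract of $N\git H$. It follows that $\dim N\git H\geq3$ and $\D^{1,1}(N\git H)\neq0$.

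By Proposition \ref{prop:forms}(1), $\D^{1,1}(N\git H)$ is a finitely generated module. Its support is closed, non-empty and stable under scaling, so it contains the vertex. Luna's slice theorem \cite{Lu} provides an affine variety $S$ with \'etale maps
\[
N\git H\longleftarrow S\longrightarrow V\git G,
\]
the first of which has the vertex in its image. By \'etale base change, $\D^{1,1}(S)\neq0$, and therefore $\D^{1,1}(V\git G)\neq0$. Also $\dim V\git G=\dim N\git H\geq3$.
\end{proof}

\section{Examples}

\subsection{Covariants of the binary cubic}

For the representation in Lemma \ref{lem:SL2}, we can write down non-trivial bundles directly. The argument is independent of Sections 2--4.

The ring $\C[V_1\oplus V_3]^{\SL_2}$ is the algebra of covariants of the binary cubic. It is generated by the cubic $u$, its discriminant $v$, its Hessian $x$, and the Jacobian $y$ of $u$ and $x$. The only relation is Cayley's syzygy (see \cite[Chapter 2]{Ol}). After rescaling the generators, the ring is
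\[
R=\C[u,v,x,y]/(u^2v-y^2+x^3).
\]
Let $B=\C[x,y]/(y^2-x^3)=\C[\tau^2,\tau^3]$ be the coordinate ring of the cusp. Then
\[
R/(u)=B[v],\qquad R/(v)=B[u],\qquad R[u^{-1}]=\C[x,y,u^{\pm1}].
\]
For $\lambda\in\C$, let $L_\lambda\subset\C[\tau]$ be the $B$-submodule generated by $1+\lambda\tau$ and $\tau^2$. These are Schanuel's invertible modules, and $\lambda\mapsto L_\lambda$ is an isomorphism $\C\cong\Pic(B)$ \cite[\S I.3]{We}. Regard $\mathcal L_\lambda=L_\lambda\otimes_BB[v]$ as an $R$-module killed by $u$. It is projective over $R/(u)$, so it has projective dimension $1$ over $R$. Using the two given generators, we obtain a projective $R$-module of rank $2$,
\[
P_\lambda=\ker(R^2\to\mathcal L_\lambda).
\]

\begin{theorem}\label{thm:cubic}
The modules $P_\lambda$ and $P_{\lambda'}$ are stably isomorphic only if $\lambda=\lambda'$. The module $P_0$ is free, and $P_\lambda$ is not stably free for $\lambda\neq0$.
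\end{theorem}
\begin{proof}
Write $K_0(R\text{ on }u)$ for the Grothendieck group of perfect complexes supported on $u=0$. There is an exact localization sequence
\[
K_1(R[u^{-1}])\xrightarrow{\ \partial\ }K_0(R\text{ on }u)\longrightarrow K_0(R).
\]
By the theorem of Bass--Heller--Swan, $K_1(R[u^{-1}])=\C^\times\times u^\Z$. So the image of $\partial$ is generated by $[R/(u)]=[\mathcal L_0]$. If $[P_\lambda]=[P_{\lambda'}]$ in $K_0(R)$, it follows that
\begin{equation}\label{eq:relation}
[\mathcal L_\lambda]-[\mathcal L_{\lambda'}]\in\Z\cdot[\mathcal L_0]\quad\text{in }K_0(R\text{ on }u).
\end{equation}

A perfect complex over $B[u]$ supported on $u=0$ is perfect over $B$. Derived base change to $R/(v)=B[u]$, restriction of scalars and the determinant therefore define a homomorphism
\[
\theta\colon K_0(R\text{ on }u)\to K_0(B[u]\text{ on }u)\to K_0(B)\to\Pic(B).
\]
The element $v$ is a non-zero-divisor on both $R$ and $\mathcal L_\lambda$, so $\theta[\mathcal L_\lambda]=L_\lambda$. Since $L_0=B$, applying $\theta$ to \eqref{eq:relation} gives $L_\lambda\cong L_{\lambda'}$, that is, $\lambda=\lambda'$. Finally, $P_0$ has the basis $(u,0)$, $(-x,1)$.
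\end{proof}

\begin{remark}
This counterexample has the least possible dimension. A quotient $V\git G$ of dimension at most $1$ is a point or a line. A quotient of dimension $2$ is isomorphic to $\C^2/\Gamma$ for a finite linear group $\Gamma$, by a theorem of R.~V.~Gurjar \cite{Gur}. Theorem \ref{thm:main}(1) applies in all these cases.
\end{remark}

\subsection{Finite groups}

\begin{example}
By Theorem \ref{thm:main}(1), every algebraic vector bundle over the symmetric power $(\A^m)^n/S_n$ is trivial, for all $m$ and $n$. Equivalently, finitely generated projective modules over rings of multisymmetric polynomials over $\C$ are free. The same holds for the diagonal invariants of any Weyl group acting on several copies of its reflection representation.
\end{example}

\subsection{Equivariant vector bundles}

Theorem \ref{thm:main} also decides the equivariant Serre problem for bundles whose fiber at the origin is a trivial representation.

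\begin{corollary}
For a complex reductive group $G$, the following are equivalent.
\begin{enumerate}
\item The identity component of $G$ is a torus.
\item If $E$ is a $G$-vector bundle over a representation $V$, and $G$ acts trivially on the fiber $E_0$, then $E$ is equivariantly isomorphic to $V\times E_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $E$ be as in (2), and let $H$ be the stabilizer of a point $v$ with closed orbit. The group $H$ is reductive and $V^H$ is connected, so $E_v\cong E_0$ as representations of $H$. Thus $H$ acts trivially on $E_v$. By Kempf's descent lemma \cite[Th\'eor\`eme 2.3]{DN}, $E$ is the pullback of a vector bundle along $\pi\colon V\to V\git G$.

Conversely, every pullback $\pi^*P$ satisfies the hypothesis in (2). Since $(\pi_*\pi^*P)^G=P$, it is equivariantly trivial if and only if $P$ is trivial. The corollary now follows from Theorem \ref{thm:main}.
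\end{proof}

\end{document}
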